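\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}
\usepackage{fullpage}
\usepackage[linktoc=page,colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\BB{\mathcal{B}}
\def\GG{\mathcal{G}}
\def\Sets{\mathcal{S}}
\def\a{\alpha}
\def\e{\varepsilon}
\def\l{\lambda}
\def\tran{\mathsf{T}}
\def\one{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Nodal domains of sparse random graphs}
\author{Claude}
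\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $C\log n/n\le p\le 1/2$, with high probability every non-leading eigenvector of the adjacency matrix of $G(n,p)$ has exactly two nodal domains. The lower bound on $p$ is optimal up to the constant $C$; the conclusion was previously known for $p\ge n^{-1/19+\e}$. The proof establishes no-gaps delocalization inside the neighborhood of every vertex. It also gives the bound $\|v\|_\infty=O(\sqrt{\log n/n})$ for all non-leading unit eigenvectors, those at the spectral edge included, down to the exact density at which complete delocalization breaks down.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A real function $v$ on the vertices of a graph cuts the graph into connected pieces of constant sign. The components of the subgraphs induced on $\{v>0\}$ and on $\{v<0\}$ are called the \emph{strong nodal domains} of $v$. The sets $\{v\ge0\}$ and $\{v\le0\}$ give rise in the same way to the \emph{weak nodal domains}. By the discrete form of Courant's theorem \cite{DGLS}, an eigenvector for the $k$-th largest adjacency eigenvalue of a connected graph has at most $k$ weak nodal domains. On a path this bound is attained for every $k$.

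\subsection{Nodal domains of random graphs}

Random graphs behave very differently from paths. Let $A$ be the adjacency matrix of the Erd\H{o}s--R\'enyi graph $G(n,p)$. We call a real eigenvector of $A$ \emph{non-leading} if its eigenvalue is not the largest one. For fixed $p$, Dekel, Lee and Linial \cite{DLL} proved that two nodal domains of such a vector cover all but a bounded number of vertices, and their experiments suggested that no exceptional vertices occur. Arora and Bhaskara \cite{AB} confirmed that there are exactly two domains when $p\ge n^{-1/19+\e}$. Nguyen, Tao and Vu \cite{NTV} showed for fixed $p$ that eigenvectors have no zero coordinates, so that weak and strong domains agree. Lopatto and Luh \cite{LL} extended the absence of zeros to polylogarithmic degrees. For dense graphs, a proof of the two-domain theorem from delocalization estimates is given in Rudelson's notes \cite{R}, and the sizes of the two domains were studied by Huang and Rudelson \cite{HR}.

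In the opposite regime of bounded degree, some eigenvectors of random regular graphs have a great many nodal domains \cite{GMMS}. So the two-domain phenomenon requires the degree to grow. How fast it must grow has remained open, and to our knowledge the range of \cite{AB} is the widest available. In this paper we determine the correct order of growth.

\subsection{Main results}

Throughout, $n$ is assumed to be sufficiently large in terms of the fixed parameters.

\begin{theorem}[Two nodal domains]\label{thm: nodal}
For every $D\ge1$ there exist $C,c>0$ such that the following holds with probability at least $1-n^{-D}$ whenever $C\log n\le np\le n/2$. Every non-leading eigenvector of $A$ has exactly two strong and exactly two weak nodal domains, and each of them contains at least $cn$ vertices.
\end{theorem}

\begin{remark}
The order $\log n$ cannot be improved. If $1\le np\le(1-\e)\log n$, then with high probability the graph has many isolated vertices. Their indicator is a non-leading eigenvector, and each of them is a nodal domain. We do not determine the best value of $C$.
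\end{remark}

Theorem~\ref{thm: nodal} comes from a local form of \emph{no-gaps delocalization}. Rudelson and Vershynin \cite{RV} proved that every sufficiently large set of coordinates carries a definite share of the mass of each eigenvector of a dense random matrix. We prove a statement of this type, with signs, for the neighborhoods of vertices. These sets may have only $C\log n$ elements.

\begin{theorem}[No gaps in neighborhoods]\label{thm: neighborhoods}
For every $D\ge1$ there exist $C,c>0$ such that the following holds with probability at least $1-n^{-D}$ whenever $C\log n\le np\le n/2$. For every non-leading unit eigenvector $v$, every vertex has at least $cnp$ neighbors $y$ with $v_y\ge c/\sqrt n$, and at least $cnp$ neighbors $y$ with $v_y\le-c/\sqrt n$.
\end{theorem}

The resolvent estimate behind this theorem also controls the largest coordinate.

\begin{theorem}[Delocalization in the sup-norm]\label{thm: sup}
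Fix $b,\tau>0$, and let $b\log n\le np\le n/2$ and $q=\sqrt{np(1-p)}$. There exists $C=C(b,\tau)$ such that with probability $1-o(1)$, the bound
$$
\|v\|_\infty\le C\sqrt{\frac{\log n}{n}}
$$
holds for all of the following unit eigenvectors $v$ of $A$:
\begin{enumerate}[(i)]
\item all non-leading eigenvectors, if $b>b_*:=1/(\log4-1)$;
\item all eigenvectors with eigenvalue $|\l|\le(2-\tau)q$, if $b>1$;
\item all eigenvectors with eigenvalue $\tau q\le|\l|\le(2-\tau)q$, for any $b>0$.
\end{enumerate}
\end{theorem}

A vector chosen uniformly from the unit sphere has sup-norm of this same order. For Erd\H{o}s--R\'enyi graphs of polylogarithmic degree, a bound with a larger power of the logarithm is due to Erd\H{o}s, Knowles, Yau and Yin \cite{EKYY}. The bound $n^{-1/2+o(1)}$ was proved by He, Knowles and Marcozzi \cite{HKM} for $np\ge C\log n$, and by Alt, Ducatez and Knowles \cite{ADK1,ADK2} in the three ranges above. The thresholds $b_*$ and $1$ are sharp even for that weaker bound, see \cite{ADK2}. Recently Henheik and Knowles \cite{HK} obtained optimal delocalization in the bulk of the spectrum of sparse Erd\H{o}s--R\'enyi graphs by a dynamical method, and they expect it to extend to the edge. Part (i) gives the sup-norm bound at the edge as well.

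\section{Outline of the argument}

Write $d=np$. If every vertex has $cd$ neighbors of each sign, then the expansion of $G(n,p)$ forces the sets $\{v>0\}$ and $\{v<0\}$ to be connected. So the task is to prove Theorem~\ref{thm: neighborhoods}.

\subsection{Reduction to a tall matrix}

The neighborhood of a vertex $x$ and the eigenvector $v$ depend on each other. To separate them, we look at only $k$ neighbors, where $\log n\ll k\ll d$. Together with $x$ they form a set $T$. The star joining them has norm about $\sqrt k$, which is small on the spectral scale $\sqrt d$. We may thus treat $T$ as independent of the graph, if we allow a small error in the eigenvector equation at the coordinates in $T$.

Here we use the key idea of \cite{RV}. An eigenvector that is too small on a set nearly solves an overdetermined linear system. In \cite{RV} such systems are ruled out by splitting the space into a large part $E^+$, on which one block of equations is well invertible, and a small part $E^-$, which is handled by the remaining independent equations and a net. For us, the first block is $A-\l$, and the additional equations are the coordinate functionals indexed by $T$. The space $E^-$ is spanned by $O(\log n)$ eigenvectors with eigenvalues near $\l$. Its net has polynomial size, so $k$ additional equations suffice.

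\subsection{Blocks of the resolvent}

Both $E^+$ and $E^-$ are controlled by one estimate. It says that a typical block of the normalized resolvent $G(z)$, of dimension about $\log n$, has bounded operator norm when $\im z\asymp\log n/n$. There are two obstacles to proving it.

\subsubsection{Too few terms in a row}
Local laws rest on the concentration of sums $d^{-1/2}\sum_{x\sim a}y_x$, where $y$ is a combination of columns of a resolvent. When $d\asymp\log n$, the available bounds on $\|y\|_2$ and $\|y\|_\infty$ do not make such a sum small with probability $1-n^{-D}$. We control the entire distribution of the coordinates of $y$. The point is that this information is already contained in the estimate we are proving. If $y$ has bounded norm on nearly all sets of size $\log n$, then its coordinates are subgaussian on the scale $1/\sqrt{\log n}$.

\subsubsection{Exceptional sets could multiply}
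This observation infers a property of one set from a property of most sets. Applying Markov's inequality at each value of $\im z$ would lose a power of $n$ each time. We instead fix a family of good sets once. The subgaussian bound for a union of two good sets follows from the triangle inequality, and consequently the same family serves for all $z$.

\subsection{Organization of the argument}

Section~\ref{s: prelim} collects the basic tools. In Section~\ref{s: reduction} we reduce Theorems~\ref{thm: nodal} and \ref{thm: neighborhoods} to a no-gaps theorem for a fixed set. In Section~\ref{s: block statement} we state the resolvent estimate and deduce Theorem~\ref{thm: sup}, and in Section~\ref{s: fixed set} we deduce the no-gaps theorem. The resolvent estimate is proved in Sections~\ref{s: quadratic} and \ref{s: block proof}.

\section{Notation and preliminaries}\label{s: prelim}

We always assume that $p\le1/2$ and $d=np\ge b\log n$ for a fixed $b>0$. Put
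$$
q=\sqrt{np(1-p)},\qquad f=\frac pq,\qquad H=\frac{A-\E A}{q},\qquad M=\frac{A+pI}{q}=H+f\one\one^\tran .
$$
Then $d/2\le q^2\le d$ and $\sqrt d/n\le f\le 1/\sqrt n$. The matrices $M$ and $A$ have the same eigenvectors. By interlacing, all eigenvalues of $M$ but the largest lie in $[-\|H\|,\|H\|]$. The normalized degrees are $\a_x=\deg(x)/d$.

We set $s=\lceil\log n\rceil$ and write $\Sets$ for the family of $s$-element subsets of $[n]$. For $T\subset[n]$, we identify $\C^T$ with the vectors in $\C^n$ supported on $T$. The restriction of a vector $y$ to $T$ is $y_T$, and the principal submatrix of $X$ on $T$ is $X_{TT}$.

\subsection{The edge process}

Let $\omega_e$ be independent uniform random variables on $[0,1]$ indexed by the pairs of vertices. For $t\in[0,1]$, define symmetric matrices with zero diagonal by
$$
A_t(e)=\one_{\{\omega_e\le tp\}},\qquad H_t(e)=\frac{1-p}{q}\cdot\frac{A_t(e)-tp}{1-tp}.
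$$
We take $A=A_1$, so $H_0=0$ and $H_1=H$. The counting process $A_t(e)$ has intensity $r_t(e)=p(1-A_{t-}(e))/(1-tp)\le2p$, and
$$
dH_t(e)=\frac{1-p}{q(1-tp)}\big(dA_t(e)-r_t(e)\,dt\big).
$$
Thus $H_t(e)$ is a martingale with at most one jump, whose size is at most $1/q$. Let $V_t(e)$ be the square of this jump if it has occurred by time $t$, and zero otherwise. Then
\begin{equation}\label{eq: V}
\frac{(1-p)A(e)}{d}\le V_1(e)\le\frac{A(e)}{(1-p)d},\qquad \E V_1(e)=\E H(e)^2=\frac1n .
\end{equation}

We use the exponential martingale of a counting process \cite[Chapter VI]{Bremaud}. For bounded real predictable $\varphi_e$, the exponential of
$\sum_e\int_0^1\varphi_e\,dA_t(e)-\sum_e\int_0^1(e^{\varphi_e}-1)r_t(e)\,dt$
has mean one. Since $e^u-1-u\le u^2e^{|u|}/2$ and $p/q^2\le2/n$, it follows that
\begin{equation}\label{eq: exponential}
\E\exp\Big(\sum_e\int_0^1\varphi_e\,dH_t(e)-\frac2n\sum_e\int_0^1\varphi_e^2\,e^{|\varphi_e|/q}\,dt\Big)\le1 .
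\end{equation}

We also use a norm bound of Bandeira and van Handel \cite[Corollary 3.12 and Remark 3.13]{BvH}. If a symmetric $n\times n$ matrix has independent centered entries bounded by $\sigma_*$, and the variances in each row sum to at most one, then its norm exceeds $3+u$ with probability at most $n\exp(-cu^2/\sigma_*^2)$. Here $c>0$ is an absolute constant. In our case,
\begin{equation}\label{eq: norm}
\P\{\|H\|>3+u\}\le n\exp(-cu^2q^2),\qquad u>0 .
\end{equation}

\begin{lemma}[Boundedness event]\label{lem: bounded}
For every $D\ge1$ there exists $B=B(b,D)\ge4$ such that the event
$$
\BB=\Big\{\sup_t\|H_t\|\le B,\quad\max_x\a_x\le B,\quad\max_x\Big|\sum_{y\ne x}V_1(xy)-\a_x\Big|\le n^{-1/5}\Big\}
$$
has probability at least $1-n^{-D-1}$.
\end{lemma}

\begin{proof}
The process $\|H_t\|$ is a submartingale and $\|H\|\le n$. By Doob's inequality,
$$
\P\Big\{\sup_t\|H_t\|>B\Big\}\le\E(\|H\|-B+1)_+\le n\,\P\{\|H\|>B-1\},
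$$
and we apply \eqref{eq: norm}. The second bound is Chernoff's inequality. If $p\le n^{-1/2}$, the third bound follows from the second and \eqref{eq: V}. If $p>n^{-1/2}$, Bernstein's inequality shows that $\sum_yV_1(xy)$ and $\a_x$ are both within $n^{-1/5}/2$ of their common mean, except with probability $\exp(-cn^{1/10})$.
\end{proof}

\subsection{Resolvents}

For $z=\l+i\eta$ with $\eta>0$, let $G=G(z)=(M-z)^{-1}$ and $g=\frac1n\tr G$. Let $m=m(z)$ be the Stieltjes transform of the semicircle law. It satisfies $m^2+zm+1=0$, $\im m>0$ and $|m|\le1$.

Given $T\subset[n]$, we write $R=R(T,z)$ for $(M_{T^cT^c}-z)^{-1}$, extended by zeros to an $n\times n$ matrix. Both $G$ and $R$ are complex symmetric. The Schur complement formulas read
\begin{gather}
(G_{TT})^{-1}=M_{TT}-z-(MRM)_{TT},\label{eq: Schur}\\
R_{xy}=G_{xy}-G_{xT}(G_{TT})^{-1}G_{Ty},\label{eq: minor}\\
Gy=Ry+G\widetilde y,\qquad\text{where }\widetilde y=(y-MRy)_T,\quad y\in\C^n.\label{eq: Gy}
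\end{gather}
The last one is verified by applying $M-z$ to both sides. By \eqref{eq: minor}, the matrix $G-R$ has rank at most $|T|$. Its norm is at most $2/\eta$, and hence
\begin{equation}\label{eq: diagonals}
\frac1n\sum_x|G_{xx}-R_{xx}|\le\frac{2|T|}{n\eta}.
\end{equation}
We will also need the Ward identity $\|Ry\|_2^2=\im(y^\tran Ry)/\eta$ for real $y$.

\subsection{The subgaussian profile of a vector}

For $y\in\C^n$, define the norm
$$
\|y\|_\psi=\inf\Big\{u>0:\ \frac1n\sum_x\exp(|y_x|^2/u^2)\le2\Big\}.
$$
This is the subgaussian norm of a uniformly chosen coordinate. We have
\begin{equation}\label{eq: psi}
\|y\|_\infty\le\sqrt{\log(2n)}\,\|y\|_\psi,\qquad\|y\|_\psi\le\frac{\|y\|_2}{\sqrt{\log n}},
\end{equation}
the latter because $n^u\le1+nu$ on $[0,1]$. The next lemma shows that the second inequality survives if the Euclidean norm is only tested on small random sets.

\begin{lemma}[Profile via sampling]\label{lem: sampling}
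Let $y\in\C^n$ satisfy $\|y_S\|_2\le1$ for all but a $2n^{-2}$ fraction of the sets $S\in\Sets$. Then $\|y\|_\psi\le3/\sqrt{\log n}$.
\end{lemma}

\begin{proof}
For $1\le j\le s$, let $U_j=\{x:|y_x|^2>1/j\}$. A set $S$ containing $j$ points of $U_j$ is exceptional. In particular $U_1$ is empty. If $|U_j|\ge j$, then the first $j$ points of a randomly ordered random $S$ lie in $U_j$ with probability
$\binom{|U_j|}{j}/\binom nj\ge(|U_j|/en)^j$. Therefore $|U_j|\le en^{1-1/j}$. This bound is also true if $|U_j|<j$.

For $1/s\le u<1$, take $j=\lceil1/u\rceil\le2/u$. We find that the fraction of coordinates with $|y_x|^2>u$ is at most $en^{-u/2}$. The same bound holds trivially for $u<1/s$ and for $u\ge1$. So the variable $Y=|y_x|\sqrt{\log n}$, with $x$ uniform in $[n]$, satisfies $\P\{Y^2>u\}\le e^{1-u/2}$ for all $u\ge0$. Integration gives $\E e^{Y^2/9}\le1+2e/7<2$.
\end{proof}

\section{Reduction of nodal domains to no-gaps delocalization on a fixed set}\label{s: reduction}

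The following result concerns one set $T$, chosen in advance. It tolerates an error in the eigenvector equation on $T$, and this will allow us to move $T$ into a neighborhood.

\begin{theorem}[No gaps on a fixed set]\label{thm: fixed set}
For every $D\ge1$ there exist $C,c,\delta>0$ and an integer $\ell$ with the following property. Let $d\ge C\log n$, and fix $T\subset[n]$ of size $k=\ell s$. Then with probability at least $1-n^{-D}$, every unit vector $v\in\R^n$ that satisfies
\begin{equation}\label{eq: approximate}
\supp\big((M-\l)v\big)\subset T,\qquad\|(M-\l)v\|_2\le\delta\|v_T\|_2
\end{equation}
for some $\l\in[-4,4]$ has at least $ck$ coordinates $y\in T$ with $v_y\ge c/\sqrt n$.
\end{theorem}

We prove this in Section~\ref{s: fixed set}. First we draw its consequences.

\subsection{Deduction of Theorem~\ref{thm: neighborhoods}}

Apply Theorem~\ref{thm: fixed set} with exponent $D+3$, and call a coordinate \emph{large} if it is at least $c/\sqrt n$. We increase $C$ so that $\sqrt k/q\le\delta$, and so that with probability at least $1-n^{-D-1}$,
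\begin{equation}\label{eq: degrees}
\|H\|\le4\qquad\text{and}\qquad\deg(x)-k\ge e^{-1/(2\ell)}d\quad\text{for all }x.
\end{equation}
This is possible by \eqref{eq: norm} and Chernoff's inequality.

Fix a vertex $x$. Let $S\subset[n]\setminus\{x\}$ have size $k-1$, and put $T=S\cup\{x\}$. Call $S$ \emph{deficient} if $M$ has a unit eigenvector with eigenvalue in $[-4,4]$ and with fewer than $ck$ large coordinates in $T$.

Add to the graph all missing edges from $x$ to $S$, and let $M'$ be the resulting normalized matrix. It has the law of $M$ conditioned on $S$ being contained in the neighborhood $N(x)$. The difference $M'-M$ is supported on $T\times T$ and has norm at most $\sqrt k/q\le\delta$. Hence every eigenvector of $M'$ with eigenvalue $\l$ satisfies \eqref{eq: approximate}. Theorem~\ref{thm: fixed set} gives
$$
\P\{S\subset N(x)\text{ and }S\text{ is deficient}\}\le p^{k-1}n^{-D-3}.
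$$
So the number $Z_x$ of deficient subsets of $N(x)$ satisfies $\E Z_x\le n^{-D-3}d^{k-1}/(k-1)!$.

Now assume \eqref{eq: degrees}, and suppose that some non-leading unit eigenvector is large at fewer than $c\deg(x)/4$ neighbors of $x$. By Markov's inequality, at least half of the $(k-1)$-subsets of $N(x)$ contain at most $ck/2$ of these neighbors. All such subsets are deficient, so
$$
Z_x\ge\frac{(\deg(x)-k)^{k-1}}{2(k-1)!}\ge\frac{e^{-s/2}d^{k-1}}{2(k-1)!}\ge\frac{d^{k-1}}{n(k-1)!}.
$$
This has probability at most $n^{-D-2}$. We take the union bound over $x$ and note that $\deg(x)\ge d/2$. This proves the claim for positive coordinates, with $c/8$ in place of $c$. For negative coordinates, replace $v$ by $-v$. \qed

\subsection{Deduction of Theorem~\ref{thm: nodal}}

With the required probability, $\|H\|\le4$ and the conclusion of Theorem~\ref{thm: neighborhoods} holds. Let $v$ be a non-leading eigenvector, and let $U$ be a component of the nonempty set $\{v>0\}$. Every vertex of $U$ has at least $cd$ neighbors in $U$. Thus
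$$
cd\,|U|\le\one_U^\tran A\one_U\le p|U|^2+4q|U|.
$$
Since $q/p\le n/\sqrt d$, we get $|U|\ge cn/2$. If $U'$ were another component, then
$$
0=\one_U^\tran A\one_{U'}\ge p|U||U'|-4q\sqrt{|U||U'|}>0,
$$
a contradiction. So $\{v>0\}$ is connected. Every vertex has a neighbor in this set, so $\{v\ge0\}$ is connected too. The same applies to $-v$. \qed

\section{Blocks of the resolvent: statement of the result}\label{s: block statement}

Alt, Ducatez and Knowles \cite{ADK1} showed that at logarithmic degrees the correct approximation to $G_{xx}$ is $-1/(z+\a_xm)$. We will work at the energies where this quantity stays bounded.

\begin{definition}[Nonresonant energies]
Let $\kappa\in(0,1]$. A number $\l\in\R$ is \emph{$\kappa$-nonresonant} for the graph if $|z+\a_xm(z)|\ge\kappa$ for all vertices $x$ and all $z=\l+i\eta$ with $0<\eta\le1$.
\end{definition}

Since $z+\a m=-1/m+(\a-1)m$, we have
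\begin{equation}\label{eq: nonresonance}
|z+\a m|\ge1-|\a-1|.
\end{equation}

\begin{theorem}[Blocks of the resolvent]\label{thm: block}
Let $b>0$, $\kappa\in(0,1]$ and $D\ge1$, and let $B$ and $\BB$ be as in Lemma~\ref{lem: bounded}. There exists $L=L(b,\kappa,D)\ge1$ such that the following holds with $\eta_0=L\log n/n$. Fix $T\subset[n]$ with $|T|\le2s$. Then with probability at least $1-n^{-D}$, the event $\BB$ occurs and
$$
\|G(\l+i\eta_0)_{TT}\|\le6/\kappa\quad\text{for all $\kappa$-nonresonant }\l\in[-B,B].
$$
\end{theorem}

\subsection{Deduction of Theorem~\ref{thm: sup}}

If $v$ is a unit eigenvector of $M$ with eigenvalue $\l$, then $|v_x|^2\le\eta_0\im G_{xx}(\l+i\eta_0)$. We apply Theorem~\ref{thm: block} with $D=2$ to all singletons. It remains to check that, with probability $1-o(1)$, the relevant energies are $\kappa$-nonresonant for some $\kappa=\kappa(b,\tau)$. The eigenvalues of $M$ and $A/q$ differ by $o(1)$, which we absorb by halving $\tau$.

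Let $h(a)=a\log a-a+1$. By Chernoff's inequality, the events $\{\a_x\ge a\}$ for fixed $a>1$ and $\{\a_x\le a\}$ for fixed $a<1$ have probability at most $\exp(-(1-o(1))h(a)d)$. Note that $h(2)=1/b_*$ and $h(0)=1$. In case (i), therefore, all $\a_x$ lie in $[\kappa,2-\kappa]$ with probability $1-o(1)$ if $\kappa$ is small, and \eqref{eq: nonresonance} applies.

For $|\l|\le2-\tau$ and $\eta\le1$ we have $\im m\ge c(\tau)>0$. Hence
$$
|z+\a m|\ge\max\big(c(\tau)\a,\ |\l|-\a\big),\qquad\a\ge0 .
$$
In case (ii), all $\a_x$ are bounded away from zero with probability $1-o(1)$. In case (iii), $|\l|$ is bounded away from zero. Either way the right hand side is bounded below. \qed

\section{No gaps on a fixed set, and proof of Theorem~\ref{thm: fixed set}}\label{s: fixed set}

We use Theorem~\ref{thm: block} with $b=1$, $\kappa=1/2$ and exponent $D+4$. This fixes $L$ and $\eta_0$. For $C$ large, with probability at least $1-n^{-D-4}$ we have $\|H\|\le4$ and $|\a_x-1|\le1/2$ for all $x$. By \eqref{eq: nonresonance}, each fixed set $S$ of size at most $2s$ therefore satisfies
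\begin{equation}\label{eq: twelve}
\|G(\l+i\eta_0)_{SS}\|\le12\quad\text{for all }\l\in[-4,4]
\end{equation}
with probability at least $1-2n^{-D-4}$.

\subsection{Decomposition of the space}

For $\l\in[-4,4]$, let $E^-\subset\R^n$ be the span of the eigenvectors of $M$ with eigenvalues within $\eta_0$ of $\l$, and let $E^+$ be its orthogonal complement. As $\l$ varies, at most $n^2$ different subspaces $E^-$ arise. Let $P^-$ be the orthogonal projection onto $E^-$. Let $G^+$ equal $(M-\l)^{-1}$ on $E^+$ and zero on $E^-$. With $G=G(\l+i\eta_0)$, the spectral theorem gives
\begin{equation}\label{eq: spectral}
P^-\preceq2\eta_0\im G,\qquad-\im G\preceq G^+-\re G\preceq\im G,\qquad(G^+)^2\preceq\frac2{\eta_0}\im G .
\end{equation}

\subsection{Vectors in the small subspace $E^-$ take both signs}

\begin{lemma}[Structure of $E^-$]\label{lem: E-}
There exists $c_0=c_0(L)\in(0,1)$ such that the following holds with probability at least $1-3n^{-D-2}$. For every $\l\in[-4,4]$ we have $\dim E^-\le24L\log n$, and every unit vector $u\in E^-$ has at least $c_0n$ coordinates $u_x\ge c_0/\sqrt n$.
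\end{lemma}

\begin{proof}
By Markov's inequality, with the stated probability $\|H\|\le4$ and \eqref{eq: twelve} holds for all but an $n^{-2}$ fraction of $S\in\Sets$. For these sets, $\|P^-_{SS}\|\le24\eta_0$. They cover $[n]$, so $\dim E^-=\tr P^-\le24n\eta_0$.

A unit vector $u\in E^-$ satisfies $\|u_S\|_2^2\le24\eta_0$ for the same sets. Lemma~\ref{lem: sampling} yields $\|u\|_\psi\le15\sqrt{L/n}$. So the variable $Y=\sqrt n\,u_x$, with $x$ uniform in $[n]$, has $\E Y^2=1$ and $\E Y^4\le C_1(L)$. By H\"older's inequality, $\E|Y|\ge C_1^{-1/2}$. Moreover,
$$
nf\,|\E Y|=\|f\one\one^\tran u\|_2\le\|Mu\|_2+\|Hu\|_2\le9,
$$
so $|\E Y|\le9/\sqrt d=o(1)$. Thus $\E Y_+\ge C_1^{-1/2}/3$. The Paley--Zygmund inequality for $Y_+$ completes the proof.
\end{proof}

\subsection{The coordinates in $T$ detect $E^-$}

By symmetry, it is enough to prove Theorem~\ref{thm: fixed set} for a uniformly random set $T$ of size $k=\ell s$, independent of the graph. Condition on a graph as in Lemma~\ref{lem: E-}. Put $\rho=\sqrt{c_0^3/(3456L)}$, and choose a $\rho$-net of the unit sphere of each $E^-$. The total number of points in these nets can be bounded by
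$$
n^2(3/\rho)^{24L\log n}=n^{C_2},
$$
where $C_2$ does not depend on $\ell$. By Hoeffding's inequality for sampling without replacement, a given net point $u$ satisfies
\begin{equation}\label{eq: net point}
\big|\{y\in T:\ u_y\ge c_0/\sqrt n\}\big|\ge c_0k/2
\end{equation}
with probability at least $1-\exp(-c_0^2k/2)$. We choose $\ell$ so large that \eqref{eq: net point} holds for all net points with probability at least $1-n^{-D-1}$.

Next, split $T$ into $\ell$ sets of size $s$ and apply \eqref{eq: twelve} to their pairwise unions. With probability at least $1-2\ell^2n^{-D-4}$ we obtain $\|G_{TT}\|\le12\ell$ for all $\l\in[-4,4]$. Then \eqref{eq: spectral} gives, for $u\in E^-$ and $h\in\R^T$,
\begin{equation}\label{eq: three bounds}
\|u_T\|_2\le\beta\|u\|_2,\qquad\|(G^+h)_T\|_2\le24\ell\|h\|_2,\qquad\|G^+h\|_2\le\frac{24\ell}{\beta}\|h\|_2,
\end{equation}
where $\beta^2=24\ell\eta_0\le24Lk/n$. All these events hold together with probability at least $1-n^{-D}$.

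\subsection{The component in $E^+$ is negligible}

Put $\delta=\rho/(48\ell)$. Let $v$ be a unit vector satisfying \eqref{eq: approximate}, and let $h=(M-\l)v$. Decompose $v=v^-+v^+$ with $v^\pm\in E^\pm$, so that $v^+=G^+h$. By \eqref{eq: three bounds},
$$
\|v_T^+\|_2\le\frac\rho2\|v_T\|_2,\qquad\text{hence}\qquad\|v_T\|_2\le2\|v_T^-\|_2\le2\beta .
$$
It follows that $\|v_T^+\|_2\le\rho\beta$ and $\|v^+\|_2\le\rho$. In particular $1-\rho\le\|v^-\|_2\le1$, and some net point $u\in E^-$ satisfies $\|v^--u\|_2\le2\rho$. Consequently $\|v_T-u_T\|_2\le3\rho\beta$.

The number of $y\in T$ with $|v_y-u_y|>c_0/(2\sqrt n)$ is thus at most
$$
\frac{36\rho^2\beta^2n}{c_0^2}\le\frac{864\rho^2Lk}{c_0^2}=\frac{c_0k}{4}.
$$
Together with \eqref{eq: net point}, this proves Theorem~\ref{thm: fixed set} with $c=c_0/4$. \qed

\section{Quadratic forms via the subgaussian profile}\label{s: quadratic}

It remains to prove Theorem~\ref{thm: block}. In view of \eqref{eq: Schur}, we need to understand the matrix $(HRH)_{TT}$. In this section we show that it concentrates, provided that the vectors $RH_tw$ have a subgaussian profile. We fix $b>0$, $\kappa\in(0,1]$ and $K\ge1$. We consider sets of size $|T|\le2s$ and points $z=\l+i\eta$ with $L\log n/n\le\eta\le1$.

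\begin{definition}[Tame pairs]\label{def: tame}
The pair $(T,z)$ is \emph{tame} if $R=R(T,z)$ satisfies
\begin{equation}\label{eq: tame}
\max_x|R_{xx}|\le K,\qquad\|RH_tw\|_2^2\le\frac K\eta,\qquad\|RH_tw\|_\psi\le\frac K{\sqrt{\log n}}
\end{equation}
for all $t\in[0,1]$ and all unit vectors $w\in\R^T$.
\end{definition}

Let $\Sigma_t$ be the diagonal $T\times T$ matrix with entries
$$
\sigma_a(t)=\sum_{x\notin T}R_{xx}V_t(ax),\qquad a\in T.
$$

\begin{proposition}[Concentration of quadratic forms]\label{prop: quadratic}
For every $D\ge1$ there exists $K'=K'(b,\kappa,K,D)$ with the following property. Let $\e\in(0,1)$, let $L\ge L_0(b,K,D,\e)$, and fix $T$ and $z$. With probability at least $1-n^{-D}$, either $(T,z)$ is not tame or all of the following hold:
\begin{gather}
\|(H_tRH_{t'})_{TT}-\Sigma_{t\wedge t'}\|\le\e\quad\text{for all }t,t'\in[0,1],\label{eq: C1}\\
\sum_{a\in T}\Big|\sigma_a(1)-\frac1n\tr R\Big|\le\e s,\label{eq: C2}\\
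\sum_{x\notin T}|R_{xx}-m|\,V_1(ax)\le\frac\kappa8+\frac{K'}n\sum_{x\notin T}|R_{xx}-m|\quad\text{for all }a\in T.\label{eq: C3}
\end{gather}
\end{proposition}

\begin{proof}
We condition on the variables $\omega_e$ with $e\subset T^c$. This fixes $R$, and we may assume that $\max_x|R_{xx}|\le K$. All quantities in the proposition now depend only on the edges between $T$ and $T^c$.

\smallskip
\emph{Step 1: fixed times and vectors.}
Fix $t,t'$ and unit vectors $w,w'\in\R^T$. Let $X_u=(H_{u\wedge t}w)_{T^c}$ and $X'_u=(H_{u\wedge t'}w')_{T^c}$. Almost surely no two edges jump simultaneously. A jump of the edge $ax$ changes only the coordinate $x$ of these vectors. The product rule therefore gives
\begin{equation}\label{eq: product}
w^\tran\big((H_tRH_{t'})_{TT}-\Sigma_{t\wedge t'}\big)w'
=\int_0^1(RX'_{u-})^\tran dX_u+\int_0^1(RX_{u-})^\tran dX'_u .
\end{equation}
Consider the first integral. Define $y(u)=RX'_{u-}$ if $u\le t$ and this vector obeys the last two bounds in \eqref{eq: tame}, and $y(u)=0$ otherwise. The process $y$ is bounded and predictable. If $(T,z)$ is tame, the integral equals
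$$
I=\sum_{a\in T}\sum_{x\notin T}\int_0^1w_a\,y_x(u)\,dH_u(ax).
$$

We apply \eqref{eq: exponential} with $\varphi_{ax}=\theta w_a\re y_x$ and $\theta=\Lambda\log n$, where $\Lambda$ is a constant to be chosen. For a given $u$, put $Y_x=|y_x(u)|\sqrt{\log n}$, and write $\langle\cdot\rangle$ for the average over $x\in[n]$. Then
$$
\langle Y^2\rangle\le K/L,\qquad\langle e^{Y^2/K^2}\rangle\le2,\qquad\theta|y_x|/q\le\gamma Y_x,\quad\text{where }\gamma=\Lambda\sqrt{2/b}.
$$
By the Cauchy--Schwarz inequality,
$$
\frac2n\sum_{a,x}\varphi_{ax}^2e^{|\varphi_{ax}|/q}
\le2\Lambda^2\log n\,\langle Y^2e^{\gamma Y}\rangle
\le2\Lambda^2\log n\,\sqrt{K/L}\,\langle Y^2e^{2\gamma Y}\rangle^{1/2}.
$$
Thanks to the subgaussian bound, the last average is at most a constant depending on $K$ and $\gamma$ only. So the right hand side is at most $\log n$ once $L$ is large in terms of $b,K,\Lambda$. Markov's inequality then gives
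\begin{equation}\label{eq: one integral}
\P\{\re I>\e/16\}\le n^{1-\Lambda\e/16}.
\end{equation}
The same bound holds for $-\re I$, for $\pm\im I$, and for the second integral in \eqref{eq: product}.

\smallskip
\emph{Step 2: all times and vectors.}
Take a $(1/4)$-net of the unit sphere of $\R^T$ with at most $9^{2s}\le n^5$ points. Divide $[0,1]$ into $\lceil n^{D+10}\rceil$ equal intervals. Choose $\Lambda=\Lambda(D,\e)$ large, and sum \eqref{eq: one integral} over all pairs of net points and all pairs of endpoints. The norm of a real matrix is at most twice the maximum of its bilinear form on the net. We apply this to the real and imaginary parts. Outside an event of probability $n^{-D-1}$, tameness thus implies \eqref{eq: C1} with $\e/2$ for all endpoints $t,t'$.

With probability at least $1-n^{-D-6}$, no interval contains two jumps. Then each $t$ lies in an interval with an endpoint $\bar t$ such that $A_t=A_{\bar t}$, and hence $\|H_t-H_{\bar t}\|\le n^{-D-9}$. Replacing $t,t'$ by $\bar t,\bar t'$ does not change $\Sigma_{t\wedge t'}$. It changes $H_tRH_{t'}$ by $o(1)$, because $\|H_t\|$ and $\|R\|$ are at most $n$. This proves \eqref{eq: C1}.

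\smallskip
\emph{Step 3: the diagonal entries on average.}
By \eqref{eq: V}, $\E\sigma_a(1)=\frac1n\tr R$. For any choice of signs, $\sum_a\pm\re(\sigma_a(1)-\E\sigma_a(1))$ is a sum of independent centered variables bounded by $K/q^2$, with total variance at most $2sK^2/q^2$. By Bernstein's inequality, it exceeds $\e s/2$ with probability at most $\exp(-c\e^2sq^2/K^2)$. The same holds for the imaginary parts. There are at most $4^s$ choices of signs, while $sq^2\ge(b/2)\log^2n$. So \eqref{eq: C2} fails with probability at most $n^{-D-1}$.

\smallskip
\emph{Step 4: the individual diagonal entries.}
Put $\rho_x=|R_{xx}-m|\le K+1$, and now let $\theta=8(D+2)\kappa^{-1}\log n$. Then
$$
\theta\rho_xV_1(ax)\le\frac{16(D+2)(K+1)}{\kappa b}=:\log K'.
$$
Since $e^u\le1+K'u$ for $0\le u\le\log K'$, independence yields
$$
\E\exp\Big(\theta\sum_{x\notin T}\rho_xV_1(ax)\Big)\le\exp\Big(\frac{\theta K'}n\sum_{x\notin T}\rho_x\Big).
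$$
Thus \eqref{eq: C3} fails for a given $a$ with probability at most $e^{-\theta\kappa/8}=n^{-D-2}$. Adding up the probabilities completes the proof.
\end{proof}

The Schur formula involves $M$, not $H$. The following deterministic lemma accounts for the difference.

\begin{lemma}[Contribution of the mean]\label{lem: mean}
Assume that $\BB$ holds, $|\l|\le B$, and $(T,z)$ is tame. Then for all $t$,
$$
\|(MRH_t-HRH_t)_{TT}\|+\|(MRM-HRH)_{TT}\|\le C\sqrt{K/L},
$$
where $C$ depends only on $B$.
\end{lemma}

\begin{proof}
Let $\one'=\one_{T^c}$ and $r=(H-z)\one'$, so $\|r\|_2\le C\sqrt n$. The identity $R(M-z)\one'=\one'$ can be written as
$$
fR\one=\frac{\one'-Rr}{n-|T|}.
$$
Since $R$ is symmetric, this gives
$$
\|fR\one\|_2\le\frac C{\eta\sqrt n},\qquad f|\one^\tran Ry|\le\frac C{\sqrt n}\big(\|y\|_2+\|Ry\|_2\big)\quad\text{for }y\in\C^n.
$$
Take $y=H_tw$ with a unit $w\in\R^T$, and then $y=f\one$. We obtain
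$$
f|\one^\tran RH_tw|\le C\sqrt{\frac K{n\eta}},\qquad f^2|\one^\tran R\one|\le\frac C{\sqrt n}+\frac C{n\eta}.
$$
It remains to substitute $M=H+f\one\one^\tran$ and to use $\|\one_T\|_2^2\le2s$ and $n\eta\ge L\log n$.
\end{proof}

\section{Proof of Theorem~\ref{thm: block} on the blocks of the resolvent}\label{s: block proof}

We decrease $\eta$ from $1$ to $\eta_0$ in small steps, as is customary in proofs of local laws since \cite{ESY}. As in \cite{ADK1}, we first solve the self-consistent equation using typical vertices and then treat the individual ones. The new point is Step 4, which recovers tameness from the bounds on the blocks.

In this section $C$ denotes constants that depend only on $b,\kappa,D$. \emph{They do not depend on $K$, $\e$ or $L$.} We will choose $K\ge B^2$ in Step 5 in terms of these constants. Let $K'$ be given by Proposition~\ref{prop: quadratic} with exponent $D+18$. We then take $\e$ sufficiently small in terms of $b,\kappa,D,K'$. Finally, we take $L$ so large that the proposition applies, and that the bounds in Lemma~\ref{lem: mean} and in \eqref{eq: diagonals} are at most $\e$ for $|T|\le2s$ and $\eta\ge\eta_0$.

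\subsection{Step 1: selecting the good sets}

Consider the grid of points $z=\l+i\eta$, where $\l\in n^{-5}\Z\cap[-B,B]$ and $\eta$ runs from $1$ to $\eta_0$ in steps of length at most $n^{-5}$. It can be taken to have at most $n^{11}$ points. In the region $\eta\ge\eta_0$, moving $z$ by $n^{-5}$ changes $G$, $R$, $g$ and $m$ by at most $n^{-3}$.

Call a set $T$ of size at most $2s$ \emph{reliable} if $\|M_{TT}\|\le\e$, and if \eqref{eq: C1}--\eqref{eq: C3} hold at every grid point $z$ for which $(T,z)$ is tame. If $p>n^{-1/2}$, the condition on $M_{TT}$ always holds, as $\|M_{TT}\|\le2s/q$. If $p\le n^{-1/2}$, then $T$ spans $j$ or more edges with probability at most $(2s^2p)^j\le n^{-j/3}$. We take $j=\lceil3D+21\rceil$ and recall that $q\to\infty$. Together with Proposition~\ref{prop: quadratic}, this shows that
\begin{equation}\label{eq: reliable}
\P\{T\text{ is not reliable}\}\le n^{-D-6}.
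\end{equation}

Call $S\in\Sets$ \emph{good} if $S\cup S'$ is reliable for all but an $n^{-2}$ fraction of $S'\in\Sets$. Let $\GG$ be the event that all but an $n^{-2}$ fraction of the sets in $\Sets$ are good. Two applications of Markov's inequality give
\begin{equation}\label{eq: good}
\P\{S\text{ is not good}\}\le n^{-D-4},\qquad\P(\GG^c)\le n^{-D-2}.
\end{equation}
Call $T$ \emph{admissible} if it is reliable and is the union of two good sets. None of these notions depends on $z$.

From now on we assume that $\BB\cap\GG$ occurs, and the argument is deterministic. We record two facts.
\begin{enumerate}[(a)]
\item If $S$ is good, then $S\cup S'$ is admissible for all but a $2n^{-2}$ fraction of $S'\in\Sets$.
\item Every vertex belongs to a good set, and hence to an admissible set.
\end{enumerate}
The second holds because an $s/n$ fraction of the sets in $\Sets$ contain a given vertex.

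Fix a $\kappa$-nonresonant number in $[-B,B]$ and round it to the grid. Let $z_0,z_1,\dots,z_J$ be the grid points with this real part, in the order of decreasing $\eta$. At all of them,
\begin{equation}\label{eq: column}
|z+\a_xm(z)|\ge3\kappa/4\quad\text{for all }x.
\end{equation}
We prove the following statement by induction on $j$:
\begin{equation}\label{eq: induction}
\text{for every admissible }T,\quad(T,z_j)\text{ is tame and }\|G(z_j)_{TT}\|\le5/\kappa .
\end{equation}
At $z_0$ we have $\|G\|\le1$ and $\|R\|\le1$, so \eqref{eq: induction} follows from \eqref{eq: psi} and $K\ge B^2$. Assume that it holds at $z_0,\dots,z_j$.

\subsection{Step 2: the self-consistent equation}

Let $z$ be one of the points $z_0,\dots,z_j$. By (b), $|G_{xx}|\le5/\kappa$ for all $x$. For admissible $T$, we combine \eqref{eq: Schur}, Lemma~\ref{lem: mean} and \eqref{eq: C1} to get
\begin{equation}\label{eq: inverse block}
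\|(G_{TT})^{-1}+z+\Sigma_1\|\le3\e .
\end{equation}
Multiplying by $G_{TT}$ and taking diagonal entries, we find $|1+(z+\sigma_a(1))G_{aa}|\le C\e$ for $a\in T$. By \eqref{eq: C2} and \eqref{eq: diagonals},
$$
\sum_{a\in T}|1+(z+g)G_{aa}|\le C\e s .
$$
By (a), this bound holds with any good set in place of $T$. We average over all sets in $\Sets$; those that are not good contribute $O(n^{-2})$. The result is
\begin{equation}\label{eq: averaged}
\frac1n\sum_x|1+(z+g)G_{xx}|\le C\e=:\e_1^2 .
\end{equation}
In particular, $|g-m|\,|g-1/m|=|g^2+zg+1|\le\e_1^2$. So $g$ is within $\e_1$ of $m$ or of $1/m$.

At $z_0$ we have $\im(1/m)\le-1$ and $\im g>0$, so $|g-m|\le\e_1$. Since $g$ and $m$ move by $o(1)$ at each step, this inequality persists as long as $|m-1/m|\ge3\e_1$. The quantity $|m-1/m|=|z^2-4|^{1/2}$ decreases along the sequence $z_0,z_1,\dots$. Once it is below $3\e_1$, either alternative gives $|g-m|\le4\e_1$. Thus $|g-m|\le4\e_1$ at $z_j$ in all cases.

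From here on, $z=z_j$. Since $|G_{xx}-m|=|m|\,|1+(z+m)G_{xx}|$, the bound \eqref{eq: averaged} implies
\begin{equation}\label{eq: typical}
\frac1n\sum_x|G_{xx}-m|\le C\sqrt\e .
\end{equation}

\subsection{Step 3: bounds on the blocks}

Let $T$ be admissible. By \eqref{eq: typical} and \eqref{eq: diagonals}, the right hand side of \eqref{eq: C3} is at most $\kappa/8+CK'\sqrt\e\le\kappa/4$. The edges inside $T$ contribute at most $\|M_{TT}\|^2\le\e^2$ to the sum $\sum_xV_1(ax)$. Using the event $\BB$, we conclude that
$$
|\sigma_a(1)-\a_am|\le\kappa/4+\e^2+n^{-1/5},\qquad|\sigma_a(t)|\le B+2
$$
for all $a\in T$ and all $t$. Now \eqref{eq: column}, \eqref{eq: inverse block}, \eqref{eq: C1} and Lemma~\ref{lem: mean} yield
\begin{equation}\label{eq: improved}
\|G_{TT}\|\le\frac4\kappa,\qquad\|(G_{TT})^{-1}\|+\|(H_tRH_t)_{TT}\|+\|(MRH_t)_{TT}\|\le C .
\end{equation}
Let $w\in\R^T$ be a unit vector, and let $y$ be either $w$ or $H_tw$. Note that $Rw=0$. By \eqref{eq: improved}, the vector $\widetilde y$ in \eqref{eq: Gy} satisfies
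\begin{equation}\label{eq: on T}
\|\widetilde y\|_2\le C,\qquad\text{and so}\qquad\|(Gy)_T\|_2=\|G_{TT}\,\widetilde y\|_2\le C .
\end{equation}

\subsection{Step 4: recovering the subgaussian profile}

Let $S$ be good, let $w\in\R^S$ be a unit vector, and let $y$ be either $w$ or $H_tw$. By (a) and \eqref{eq: on T}, the bound $\|(Gy)_{S'}\|_2\le C$ holds for all but a $2n^{-2}$ fraction of $S'\in\Sets$. The vector $Gy$ does not depend on $S'$. Lemma~\ref{lem: sampling} therefore gives $\|Gy\|_\psi\le C/\sqrt{\log n}$.

Now let $T$ be admissible. Every $w\in\C^T$ is a combination, with coefficients $1$ and $i$, of four real vectors that are supported on good sets and have norm at most $\|w\|_2$. By the triangle inequality,
\begin{equation}\label{eq: profile}
\|Gw\|_\psi+\|GH_tw\|_\psi\le\frac{C\|w\|_2}{\sqrt{\log n}}\qquad\text{for all }w\in\C^T,\ t\in[0,1].
\end{equation}

We can now check the three conditions in \eqref{eq: tame}. First, \eqref{eq: profile} and \eqref{eq: psi} show that the row $G_{xT}$ has Euclidean norm at most $C$ for every $x$. So \eqref{eq: minor} and \eqref{eq: improved} give $|R_{xx}|\le C$. Second, the Ward identity and \eqref{eq: improved} give $\|RH_tw\|_2^2\le C/\eta$ for unit $w\in\R^T$. Third, for $y=H_tw$ we have $Ry=Gy-G\widetilde y$, where $\widetilde y\in\C^T$ is bounded as in \eqref{eq: on T}. Applying \eqref{eq: profile} to both terms gives $\|RH_tw\|_\psi\le C/\sqrt{\log n}$.

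\subsection{Step 5: completing the induction}

We have shown that, for all admissible $T$, the bounds \eqref{eq: tame} hold at $z_j$ with a constant $C_*=C_*(b,\kappa,D)$ in place of $K$. We have also shown that $\|G(z_j)_{TT}\|\le4/\kappa$. Choose $K=\max(B^2,C_*+1)$. Passing to $z_{j+1}$ changes the resolvents by at most $n^{-3}$ in norm. In view of \eqref{eq: psi}, the statement \eqref{eq: induction} holds at $z_{j+1}$.

By induction, it holds at $z_J$. Undoing the rounding, we see that on $\BB\cap\GG$ the bound of Theorem~\ref{thm: block} holds for all admissible sets, and hence for their subsets. Finally, a fixed set $T$ of size at most $2s$ is contained in a fixed union $S\cup S'$ with $S,S'\in\Sets$. By Lemma~\ref{lem: bounded}, \eqref{eq: reliable} and \eqref{eq: good}, with probability at least $1-n^{-D}$ the event $\BB\cap\GG$ occurs and this union is admissible. The proof is complete. \qed

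\end{document}
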